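\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\seps}{\sqrt{\eps}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

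\begin{document}

\title{Separatrix splitting near multiple resonances\\ for trigonometric polynomial perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a convex near-integrable Hamiltonian at a resonance of multiplicity $1+m$, $m\geq0$, with $n\geq2$ fast frequencies $\omega/\seps$. The perturbation is a trigonometric polynomial of degree $N$ in the fast angles. The Melnikov integral then misses the dominant harmonics of the splitting, which first appear at an order of perturbation theory tending to infinity as $\eps\to0$. We show that the splitting is governed by the successive minima $E_1\leq\dots\leq E_n$ on $\Z^n$ of the norm
$$
\frac{|k|_\infty}{N}\log\frac1\eps+\frac{\rho\,|k\cdot\omega|}{\seps},
$$
where $\rho$ is the analyticity width of the unperturbed separatrix. For badly approximable $\omega$ and almost every perturbation, the whiskers intersect transversely at angles $e^{-(1+o(1))E_j}$, as $\eps\to0$ along a set of density one. Here $E_j\asymp\eps^{-1/(2n)}|\log\eps|^{1-1/n}$. The matching upper bounds hold for every perturbation, every Diophantine $\omega$ and all small $\eps$. No second small parameter is needed.
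\end{abstract}

\section{Introduction and main result}

The aim of this paper is to find the true size of exponentially small separatrix splitting when there are several fast frequencies and the perturbation has finitely many harmonics. The classical models of the subject, such as those of Arnold and Thirring, have finitely many harmonics. The existing sharp lower bounds require infinitely many.

Consider a natural system on $\T^{n}\times\T^{1+m}$, $\T=\R/2\pi\Z$, near a resonance of multiplicity $1+m$:
\begin{equation}\label{orig}
\omega\cdot J+\tfrac12 J\cdot J+K(Y)+\eps U(x)+\eps\mu V(\varphi,x).
\end{equation}
Here $n\geq2$, the pairs $(\varphi,J)$ and $(x,Y)$ are conjugate, $K$ is a positive definite quadratic form, and $U,V$ are real trigonometric polynomials. We take $\mu=\eps^p$ with a fixed $p\geq0$. The main case is $p=0$, in which $\eps$ is the only small parameter. Putting $J=\seps I$, $Y=\seps y$ and rescaling time, we get
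\begin{equation}\label{model}
H=w\cdot I+H_0+\mu V(\varphi,x),\qquad
H_0=\tfrac12 I\cdot I+K(y)+U(x),\qquad w=\frac{\omega}{\seps}.
\end{equation}

Rudnev and Ten \cite{RT} studied this model for small $\mu$, with $K+U$ a toroidal pendulum. They described the splitting by a function on $\T^n$ whose Fourier coefficients are $O(\mu e^{-\rho|k\cdot w|-\sigma|k|})$, and left open its comparison with the Melnikov integral. For badly approximable $\omega$ their estimate bounds the splitting by $\exp(-c\eps^{-1/(2n)})$. If $V$ is a trigonometric polynomial, the Melnikov integral is $O(\exp(-c\eps^{-1/2}))$. We shall see that neither is the true size.

Throughout, $|k|=\max_j|k_j|$. Fix an integer $N\geq1$ and a finite-dimensional normed space $\cG$ of real trigonometric polynomials in $x$ that contains the constants. Let $\cV$ be the finite-dimensional space of real functions
$$
V(\varphi,x)=\sum_{0<|k|\leq N}V_k(x)e^{ik\cdot\varphi},\qquad V_k\in\cG\otimes\C,\qquad \|V\|=\sum_k\|V_k\|,
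$$
and let $\cV_\C$ be its complexification. ``Almost every $V$'' refers to Lebesgue measure on $\cV$.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $\omega$ is Diophantine: $|k\cdot\omega|\geq c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^n\setminus\{0\}$.
\item The origin is a non-degenerate local maximum of $U$, with $U(0)=0$. The system $K+U$ has an orbit $\gamma(t)=(x(t),y(t))$ homoclinic to it. Every bounded solution of the variational equation along $\gamma$ is a multiple of $\dot\gamma$.
\item $\gamma$ is holomorphic for $|\im t|<\rho$, and $\cG$ detects this width. Namely, put
$$
\hat G(\Omega)=\int_\R[G(x(t))-G(0)]e^{i\Omega t}\,dt.
$$
For each $\kappa>0$ there is $c>0$ such that, for every real $\Omega$, some $G\in\cG$ of unit norm satisfies $|\hat G(\Omega)|\geq ce^{-(1+\kappa)\rho|\Omega|}$.
\end{enumerate}
\end{assumption}
The toroidal pendulum of \cite{RT} satisfies (ii) and (iii) for every $m\geq0$, as soon as $\cos x_0\in\cG$; see Section 2. The restrictions on its characteristic exponents imposed in \cite{RT} are not needed. We call $\omega$ \emph{badly approximable} if (i) holds with $\tau=n-1$.

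Let us describe the geometry. For $V=0$ the torus $\cT_0=\{I=0,\,x=0,\,y=0\}$ is invariant. Its whiskers are Lagrangian manifolds of dimension $n+1+m$, which meet along $\T^n\times\gamma$. After perturbation we look for homoclinic orbits near this cylinder. At the point $t=0$ of such an orbit, the tangent planes to the whiskers make $n+1+m$ principal angles. One is zero, because of the flow direction, and $m$ are bounded away from zero. The other $n$ are the \emph{splitting angles}
$$
\vartheta_1\geq\dots\geq\vartheta_n\geq0.
$$
The orbit is transverse in its energy level if and only if $\vartheta_n>0$. Its \emph{action} is the integral along it of a primitive of the symplectic form that vanishes on the torus. The difference of the actions of two homotopic orbits does not depend on the primitive.

The size of the splitting is encoded in the norm
\begin{equation}\label{cost}
\cE(k)=\frac{|k|}{N}\log\frac1{\eps\mu}+\frac{\rho\,|k\cdot\omega|}{\seps}.
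\end{equation}
The first term is the price of creating the harmonic $k$ from those of $V$. The second comes from the singularity of $\gamma$. Choose $k^1,\dots,k^n\in\Z^n$ successively, so that $k^j$ minimizes $\cE$ outside the span of its predecessors, and put $E_j=\cE(k^j)$. Testing $\cE$ on the coordinate vectors, and using that $\omega$ is non-resonant, we get
\begin{equation}\label{crude}
E_n\leq C\eps^{-1/2},\qquad E_1/\log(1/\eps)\to\infty\quad(\eps\to0).
\end{equation}
A set of values of $\eps$ has \emph{density one} if its relative measure in $(0,\eps_0)$ tends to $1$ as $\eps_0\to0$.

\begin{theorem}\label{main}
Let Assumption \ref{ass} hold. For every $V\in\cV$ and all small $\eps$, the Hamiltonian (\ref{model}) has a whiskered torus with frequency $w$ and a family of at least $n+1$ homoclinic orbits near $\T^n\times\gamma$, with the following properties.
\begin{enumerate}
\item For every $V$, all these orbits satisfy $\vartheta_j\leq e^{-(1-o(1))E_j}$, $j=1,\dots,n$, as $\eps\to0$.
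\item For almost every $V$, as $\eps\to0$ along a set of density one, the largest difference between their actions is $e^{-(1+o(1))E_1}$.
\item Let $\omega$ be badly approximable. For almost every $V$, as $\eps\to0$ along a set of density one, the family has at least $2^n$ orbits, all of them are transverse, and
$$
\vartheta_j=e^{-(1+o(1))E_j},\qquad j=1,\dots,n.
$$
\end{enumerate}
\end{theorem}

Together with Proposition \ref{lattice}, this gives the following law.

\begin{corollary}
In case (iii), all the splitting angles satisfy
$$
-\log\vartheta_j\asymp\eps^{-\frac1{2n}}\Big(\log\frac1\eps\Big)^{1-\frac1n}.
$$
\end{corollary}

For example, take the standard pendulum, $n=2$, $N=1$, $p=0$ and $\omega=(1,\frac{\sqrt5-1}2)$. Then $k^1$ is a Fibonacci vector, and $E_1/\big(\eps^{-1/4}\sqrt{\log(1/\eps)}\big)$ oscillates asymptotically between $C_0=(2\pi/\sqrt5)^{1/2}$ and $C_0\cosh(\frac12\log\frac{1+\sqrt5}2)$. In this example two free parameters suffice: the theorem holds for
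\begin{equation}\label{two}
V=(s_1+s_2\cos x_0)\,[\,1-(1+2\cos\varphi_1)(1+2\cos\varphi_2)\,]
\end{equation}
and almost every $(s_1,s_2)\in\R^2$. This is shown at the end of Section 4.

\medskip\noindent{\em Remark.} Upper bounds for splitting with several fast frequencies are found in \cite{Ga,Sa,LMS,RT}. Lower bounds and asymptotics were obtained in \cite{DGJS,Sa,DGG1,DGG2,DGG3}. There the perturbation has infinitely many harmonics of prescribed size, and $\mu$ is small enough for the Melnikov integral to dominate. The examples of \cite{LM} are constructed specially. For finitely many harmonics, Sim\'o \cite{Si} and Sim\'o and Valls \cite{SV} showed, by formal and numerical arguments, that the dominant harmonics arise only after many averaging steps; see also \cite{Lo}. Theorem \ref{main} confirms this mechanism for typical polynomials. We know of no earlier proof of a sharp lower bound in this regime.

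\medskip\noindent{\em Remark.} The proof never sums the perturbation series for a real $V$. It computes one derivative of the splitting at a \emph{complex} perturbation, where the system uncouples and all terms have the same sign. A Remez inequality then carries the resulting bound to most real $V$. Positivity of this kind is familiar from the semi-standard map \cite{Da}. Polynomial estimates in a parameter were used in a related way by P\'erez-Marco \cite{PM}. Our splitting function comes from a Lyapunov--Schmidt reduction in complex time, in the spirit of \cite{An,BB}.

\medskip\noindent{\em Remark.} The lower bounds have exceptional sets, both in $V$ and in $\eps$. They do not decide the size of the splitting for one prescribed polynomial, such as Arnold's.

\section{Unperturbed system analysis}

We first check Assumption \ref{ass} for the toroidal pendulum, given by
$$
K=\sum_{i=0}^m\frac{y_i^2}{2l_i^2},\qquad U=\sum_{i=0}^m l_i\Big(\prod_{j=i}^m\cos x_j-1\Big),\qquad 0<l_0<\dots<l_m.
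$$
Take $x_0(t)=4\arctan e^{t/\sqrt{l_0}}$ and $x_1=\dots=x_m=0$. The transverse variational equations are $l_i^2\ddot\xi_i=(l_0\cos x_0+l_1+\dots+l_i)\xi_i$. Their coefficients are positive and bounded away from zero, so they have no non-zero bounded solutions. Moreover $\rho=\pi\sqrt{l_0}/2$, and $G=\cos x_0$ gives $\hat G(\Omega)=-2\pi l_0\Omega/\sinh(\rho\Omega)$.

We return to the general case. Fix $\delta\in(0,1)$ and put
$$
\rho'=(1-\delta)\rho,\qquad \Sigma=\{|\im t|\leq\rho'\},\qquad \chi(t)=e^{-t^2}/\sqrt\pi.
$$
Constants $C$ may depend on $\delta$ and on other fixed data, but not on $\eps$ or $k$. Write $z=(x,y)$. Let $\cJ$ be the standard symplectic matrix and $L(t)=\cJ D_z^2H_0(\gamma(t))$. Dot products are bilinear.

Choose $\nu>0$ smaller than all positive characteristic exponents of the origin. Flowing for a bounded imaginary time near the origin shows that $\gamma$ approaches it like $O(e^{-\nu|\re t|})$, uniformly in $\Sigma$. For functions on $\Sigma$, or on a horizontal line, put
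$$
|F|_\nu=\sup e^{\nu|\re t|}|F(t)|,\qquad |Z|_*=\sup|\psi|+|(I,\zeta)|_\nu,\quad Z=(\psi,I,\zeta).
$$
Here $\psi,I\in\C^n$ and $\zeta\in\C^{2+2m}$. Given $\Omega\in\R$ and $F=(F_1,F_2,F_3)$, consider the following system for $Z$ and constants $\lambda\in\C^n$, $\ell\in\C$:
\begin{equation}\label{lin}
\begin{gathered}
(\partial_t+i\Omega)\psi-I=F_1,\qquad
(\partial_t+i\Omega)I+\lambda e^{-i\Omega t}\chi=F_2,\\
(\partial_t+i\Omega)\zeta-L\zeta-\ell e^{-i\Omega t}\chi\,\cJ\dot\gamma=F_3,\\
\int_\R e^{i\Omega t}\chi\,\psi\,dt=0,\qquad \int_\R e^{i\Omega t}\chi\,\dot\gamma\cdot\zeta\,dt=0.
\end{gathered}
\end{equation}

\begin{proposition}\label{linear}
If $F$ is holomorphic on $\Sigma$ and $|F|_\nu<\infty$, then (\ref{lin}) has a unique solution with $|Z|_*<\infty$. Uniformly in $\Omega$,
$$
|Z|_*+e^{\rho'|\Omega|}(|\lambda|+|\ell|)\leq C|F|_\nu.
$$
\end{proposition}
{\bf Proof.} First let $\Omega=0$, and pose the problem, integrals included, on a single line $\im t=s$, $|s|\leq\rho'$. Decay of $I$ forces $\lambda=\int F_2$. Then $I$ is found by integration, and so is $\psi$, whose constant is fixed by the first constraint.

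The operator $\partial_t-L$ has hyperbolic limits at both ends, equal to each other. By Palmer's lemma \cite{Pa} it is Fredholm of index zero in the weighted norms, and its range is the annihilator of the bounded solutions of the adjoint equation. A decaying solution on our line continues to a decaying solution on $\R$. So the kernel is spanned by $\dot\gamma$, and the cokernel by $\cJ\dot\gamma$. By Cauchy's theorem, $\int\chi\,\dot\gamma\cdot\dot\gamma$ has the same positive value on all the lines. Hence $\ell$ and $\zeta$ are uniquely determined. We get $|Z|_*+|\lambda|+|\ell|\leq C|F|_\nu$ on each line, uniformly in $s$ by compactness.

If $F$ is holomorphic, the solution on $\R$ continues to $\Sigma$ by the differential equations. Gronwall's inequality on vertical segments keeps its norm finite, and the constraints persist by Cauchy's theorem. So it restricts to the solution on every line.

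For general $\Omega$, apply this to $e^{i\Omega t}Z$ and $e^{i\Omega t}F$. The factor $e^{i\Omega t}$ has constant modulus $e^{-\Omega s}$ on the line $\im t=s$. Thus $|Z|_*+e^{\Omega s}(|\lambda|+|\ell|)\leq C|F|_\nu$ on that line. Take the supremum over $s$. $\Box$

\medskip
The second ingredient concerns the rotators alone, in a complex potential. Put $D=w\cdot\partial_\theta$. Let $\cA\subset\Z^n$ be a finite set lying in an open half-space, with $A\cdot A'\geq0$ for all $A,A'\in\cA$. Put
\begin{equation}\label{special}
f(\varphi)=-\sum_{A\in\cA}e^{iA\cdot\varphi}.
\end{equation}
An invariant torus $\varphi=\theta+u(\theta)$ of the rotators with potential $\mu f$ satisfies
\begin{equation}\label{rot}
D^2u=-\mu\nabla f(\theta+u).
\end{equation}

\begin{lemma}\label{positive}
Let $u$ solve (\ref{rot}), and suppose that all its harmonics are non-empty sums of elements of $\cA$. For $B\in\cA$, let $c_B(l)$ be the $l$th Fourier coefficient of $e^{iB\cdot(\theta+u)}$. Then $c_B(l)\geq0$. If $A_1,\dots,A_r\in\cA$ have partial sums $l^1,\dots,l^r$, then
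\begin{equation}\label{chain}
c_{A_r}(l^r)\geq\prod_{i=1}^{r-1}\frac{\mu\,A_i\cdot A_{i+1}}{(l^i\cdot w)^2}.
\end{equation}
\end{lemma}
{\bf Proof.} Put $v=iu$. Equation (\ref{rot}) reads
$$
v_l=\frac{\mu}{(l\cdot w)^2}\sum_{A\in\cA}A\,c_A(l),\qquad\text{where}\quad \sum_l c_A(l)e^{il\cdot\theta}=e^{iA\cdot\theta}e^{A\cdot v}.
$$
Order the harmonics by a linear functional that is positive on $\cA$. Then $c_A(l)$ is a polynomial, with non-negative coefficients, in the numbers $A\cdot v_{l'}$ with $l'$ preceding $l$. By induction, $c_A(l)\geq0$ and $A\cdot v_l\geq0$. Keeping only the linear term of the exponential gives
$$
c_{A'}(l+A')\geq A'\cdot v_l\geq\frac{\mu\,A\cdot A'}{(l\cdot w)^2}\,c_A(l).
$$
Since $c_A(A)=1$, (\ref{chain}) follows. $\Box$

\medskip
Suppose $k\neq0$ has non-negative entries and $|k\cdot\omega|\leq C$. Put $r=\lceil|k|/N\rceil$ and $l^i=\lfloor ik/r\rfloor$, the integer part being taken in each coordinate. The increments $A_i=l^i-l^{i-1}$ have entries in $[0,N]$. In a coordinate where $k$ is largest, all the increments are at least $1$, so $A_i\cdot A_{i+1}\geq1$. The points $l^i$ stay within a bounded distance of the segment $[0,k]$, so $|l^i\cdot w|\leq C/\seps$. Hence, if $\cA$ contains these increments,
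\begin{equation}\label{lind}
c_{A_r}(k)\geq(\eps\mu/C)^{|k|/N}.
\end{equation}

\section{Structural stability theory}

We need the perturbed torus and its splitting function for complex $V$, including some very large ones.

\subsubsection*{Notation}
Put $V^\sigma(\varphi,x)=V(\varphi+\sigma,x)$ for $\sigma\in\C^n$. Let
$$
\cD=\{|\im\varphi|<2,\ |\im x|<R_1,\ |I|<R_1,\ |y|<R_1\},
$$
with sup-norms on the coordinates. Here $R_1>1$ is so large that $|\im x(t)|,|y(t)|<R_1-1$ on $\Sigma$. Fix $R\geq1$.

\subsubsection*{Structural stability theorem}

\begin{theorem}\label{sst}
For small $\eps$ there is an open set $\fB\subset\cV_\C$, invariant under real translations of $\varphi$, that contains the ball $\|V\|\leq\eps^{-1/4}$ and all the potentials
\begin{equation}\label{tube}
V^\sigma,\qquad \|V\|\leq R,\qquad \sum_j|\im\sigma_j|\leq\frac{1-\delta}{N}\log\frac1{\eps\mu}.
\end{equation}
For $V\in\fB$ there is a holomorphic canonical map $\Theta_V$ on $\cD$ with the following properties.
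\begin{enumerate}
\item $H\circ\Theta_V={\rm const}+\tilde H$, where $\tilde H=w\cdot I+H_0+P$ and $\sup_\cD|P|\leq C\seps$. Both $P$ and $dP$ vanish on $\cT_0$.
\item $\Theta_V$ is holomorphic in $V$, and $\Theta_0={\rm id}$. For real $\sigma$, the map $\Theta_{V^\sigma}$ is the conjugate of $\Theta_V$ by the translation $\varphi\mapsto\varphi+\sigma$. If $V$ does not depend on $x$, then $\Theta_V$ is the product of a map of $(\varphi,I)$ and the identity in $z$.
\item If $V$ is real and $\|V\|\leq R$, then $\Theta_V$ is real and $O(\seps)$-close to the identity.
\end{enumerate}
\end{theorem}
The proof is given in Section 5. For real $V$, the image $\Theta_V(\cT_0)$ is the whiskered torus of Theorem \ref{main}. We now construct its splitting function.

\begin{proposition}\label{split}
For small $\eps$ and $V\in\fB$ there is an analytic function $\fS(\alpha;V)$ of $\alpha\in\T^n$ with the following properties.
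\begin{enumerate}
\item Its Fourier coefficients $\fS_k(V)$, $k\neq0$, are holomorphic in $V$, and
$$
|\fS_k(V)|\leq e^{-|k|-\rho'|k\cdot w|},\qquad \fS_k(V^\sigma)=e^{ik\cdot\sigma}\fS_k(V)\quad(\sigma\in\R^n).
$$
\item If $V$ is real and $\|V\|\leq R$, then $\fS$ is real. Its critical points $\alpha$ give distinct homoclinic orbits near $\T^n\times\gamma$, with actions $\fS(\alpha)$. Up to factors between $\eps^{C}$ and $\eps^{-C}$, the splitting angles are the moduli of the eigenvalues of $D^2\fS(\alpha)$.
\item Let $f\in\fB$ be independent of $x$, and let $\varphi=\theta+u(\theta)$ on $\Theta_f(\theta,0,0,0)$. For $g=G(x)e^{iB\cdot\varphi}\in\cV_\C$,
\begin{equation}\label{var}
\frac{d}{ds}\Big|_{s=0}\fS_k(f+sg)=-\mu\,\hat G(k\cdot w)\,\big[e^{iB\cdot(\theta+u)}\big]_k ,
\end{equation}
where $[\,\cdot\,]_k$ is the $k$th Fourier coefficient.
\end{enumerate}
\end{proposition}
{\bf Proof.} We work with $\tilde H$. We seek $Z(t,\theta)=(\psi,I,\zeta)$ on $\Sigma\times\T^n$ and functions $\lambda(\alpha),\ell(\alpha)$ with the following property. For each $\alpha$, substituting $\theta=\alpha+wt$ into
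$$
\varphi=\theta+\psi,\qquad I,\qquad z=\gamma(t)+\zeta
$$
should give an orbit of the Hamiltonian
\begin{equation}\label{forced}
\tilde H+\chi(t)\big(\lambda(\alpha)\cdot\varphi+\ell(\alpha)\,\dot\gamma(t)\cdot z\big),
\end{equation}
subject to
\begin{equation}\label{gauge}
\int_\R\chi\,\psi\,dt=0,\qquad\int_\R\chi\,\dot\gamma\cdot\zeta\,dt=0.
\end{equation}
Expand in Fourier series in $\theta$, noting that $\lambda(\alpha)=\sum\lambda_ke^{ik\cdot\theta}e^{-ik\cdot wt}$. The $k$th harmonic of these conditions is (\ref{lin}), with $\Omega=k\cdot w$ and with $F$ the $k$th harmonic of
$$
\mathcal N(Z)=X_P(\theta+\psi,I,\gamma+\zeta)+\big(0,\,0,\,\cJ\nabla_zH_0(\gamma+\zeta)-\dot\gamma-L\zeta\big).
$$
Here $X_P$ is the Hamiltonian vector field of $P$.

Use the norms $\|Z\|=\sum e^{|k|}|Z_k|_*$ and $\|F\|=\sum e^{|k|}|F_k|_\nu$, and expand $\mathcal N$ in powers of $Z$. By Cauchy's estimates the coefficients are bounded for $|\im\theta|<3/2$, and grow at most geometrically with the degree. Since $X_P$ vanishes on $\cT_0$, the coefficients of the monomials in $\psi$ alone carry the factor $\seps\,e^{-\nu|\re t|}$. Every other monomial contains $I$ or $\zeta$, and so decays. The norms are submultiplicative. Hence, for small $\|Z\|$,
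$$
\|\mathcal N(Z)\|\leq C(\seps+\|Z\|^2),\qquad \|D\mathcal N(Z)\|\leq C(\seps+\|Z\|).
$$
Proposition \ref{linear} and the contraction principle give a unique small solution. It is holomorphic in $V$, real for real $V$, and equivariant under real translations. It satisfies
\begin{equation}\label{sol}
\|Z\|+\sum_ke^{|k|+\rho'|k\cdot w|}(|\lambda_k|+|\ell_k|)\leq C\seps.
\end{equation}

Along the orbit with parameter $\alpha$, define
$$
\fS(\alpha)=\int_\R(I\cdot\dot\varphi+y\cdot\dot x-\tilde H)\,dt.
$$
The integrand decays exponentially. Vary $\alpha$ and $V$, and integrate by parts. The boundary terms vanish because $I,y\to0$. By the equations of motion for (\ref{forced}), the variation of the orbit contributes $\int\chi\,(\lambda\cdot\delta\varphi+\ell\,\dot\gamma\cdot\delta z)\,dt$. By (\ref{gauge}) this equals $\lambda\cdot\delta\alpha$. Thus
\begin{equation}\label{grad}
\nabla_\alpha\fS=\lambda,\qquad \partial_V\fS=-\int_\R\partial_V\tilde H\,dt.
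\end{equation}
The first identity and (\ref{sol}) prove (i).

Since $\tilde H\to0$ at both ends of the orbit, integrating $d\tilde H/dt$ gives
$$
\lambda\cdot\int\chi\,\dot\varphi\,dt+\ell\int\chi\,\dot\gamma\cdot\dot z\,dt=0.
$$
As $\dot z=\dot\gamma+O(\seps)$, this can be written as
\begin{equation}\label{energy}
\ell(\alpha)=-b(\alpha)\cdot\lambda(\alpha),\qquad b=O(\eps^{-1/2}).
\end{equation}
At a critical point of $\fS$ both multipliers therefore vanish, and we have a true homoclinic orbit, with action $\fS(\alpha)$.

Suppose two critical points give the same orbit up to a time shift. The shift is small, because both orbits are close to $\gamma(t)$. The second constraint in (\ref{gauge}) then forces it to be zero, and the first shows that the two values of $\alpha$ agree. The statement about the angles is Proposition \ref{angles}. This proves (ii).

For $V=f$, the function $P$ depends only on $(\varphi,I)$ and is $O(I^2)$, so $Z=0$. The orbit is $Z_\alpha(t)=(\alpha+wt,0,\gamma(t))$. We compare it with the orbit $T_\alpha(t)=(\alpha+wt,0,0)$ on $\cT_0$. The derivative at $s=0$ of $\Theta_f^{-1}\circ\Theta_{f+sg}$ is a symplectic vector field. Its Hamiltonian $\Gamma$ is periodic in $(\varphi,x)$ up to a linear function. Along any orbit of $\tilde H$,
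$$
\partial_s\tilde H=\mu\,g\circ\Theta_f-\frac{d\Gamma}{dt}+{\rm const}.
$$
The left side vanishes along $T_\alpha$. Subtract this identity for $T_\alpha$ from the one for $Z_\alpha$, and integrate. The limits of $\Gamma(Z_\alpha)-\Gamma(T_\alpha)$ at $\pm\infty$ do not depend on $\alpha$. So (\ref{grad}) gives, up to a constant,
$$
\partial_s\fS=-\mu\int_\R[G(x(t))-G(0)]\,e^{iB\cdot(\theta+u(\theta))}\big|_{\theta=\alpha+wt}\,dt.
$$
Taking Fourier coefficients proves (iii). $\Box$

\section{Conclusion of the proof of Theorem \ref{main}}

Let $V$ be real, with $\|V\|\leq R$. The identity $\fS_k(V^\sigma)=e^{ik\cdot\sigma}\fS_k(V)$ extends holomorphically to all $\sigma$ in (\ref{tube}). Choose $\sigma$ purely imaginary, along a coordinate in which $|k_j|=|k|$, so that $|e^{ik\cdot\sigma}|=(\eps\mu)^{-(1-\delta)|k|/N}$. Applying Proposition \ref{split}(i) to $V^\sigma$, we obtain
\begin{equation}\label{upper}
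|\fS_k(V)|\leq e^{-|k|}\,e^{-(1-\delta)\cE(k)},\qquad k\neq0.
\end{equation}
The next proposition shows that this is sharp for the harmonics that matter.

\begin{proposition}\label{lower}
Let $\kappa\in(0,1)$. For almost every $V\in\cV$ with $\|V\|\leq R$, the set of $\eps$ for which
$$
|\fS_{k^j}(V)|\geq e^{-(1+\kappa)E_j},\qquad j=1,\dots,n,
$$
has density one.
\end{proposition}
{\bf Proof.} Fix a small $\eps$, and write $k=k^j$, $E=E_j$. By (\ref{crude}), $|k\cdot\omega|\leq C$. Reversing the signs of some angles, we may suppose that the entries of $k$ are non-negative.

\emph{A complex perturbation with large splitting.} Let $\cA$ consist of all non-zero integer vectors with entries in $[0,N]$, and let $f\in\cV_\C$ be given by (\ref{special}). The function $u$ of Proposition \ref{split}(iii) solves (\ref{rot}).

To find its harmonics, let the coefficients $f_A$, $A\in\cA$, vary. By Theorem \ref{sst}(ii), $u$ is holomorphic in them, vanishes when they vanish, and is equivariant under translations. So the Taylor coefficient of $\prod f_A^{n_A}$ in $u$ is a multiple of $e^{i\sum n_AA\cdot\theta}$. Hence Lemma \ref{positive} applies.

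Take $B=A_r$ as in (\ref{lind}), and take $G$ from Assumption \ref{ass}(iii) for $\Omega=k\cdot w$. Then (\ref{var}) gives
$$
\Big|\frac{d}{ds}\Big|_{s=0}\fS_k(f+sg)\Big|\geq c\,\mu\,(\eps\mu/C)^{|k|/N}e^{-(1+\kappa/8)\rho|k\cdot w|}\geq e^{-(1+\kappa/5)E}.
$$
The last step uses $|k|=O(E/\log(1/\eps))$ and $\log(1/\eps)=o(E)$. The potentials $f$ and $g$ are bounded independently of $\eps$. By Cauchy's estimate there is a fixed $R_2\geq R$ such that
\begin{equation}\label{onepoint}
\sup\{|\fS_k(V)|:\ V\in\cV_\C,\ \|V\|\leq R_2\}\geq e^{-(1+\kappa/4)E}.
\end{equation}

\emph{Polynomial approximation.} The function $\fS_k$ is holomorphic and bounded by $1$ for $\|V\|\leq\eps^{-1/4}$. Let $\Pi$ be its Taylor polynomial at $0$ of degree
$$
d=\lceil15E/\log(1/\eps)\rceil.
$$
For $\|V\|\leq R_2$,
$$
|\fS_k-\Pi|\leq\sum_{i>d}(R_2\eps^{1/4})^i\leq\eps^{d/5}\leq e^{-3E}.
$$
Let $\mathcal B$ be the real ball $\|V\|\leq R$. By the Bernstein--Walsh inequality, the supremum of $|\Pi|$ on the complex ball in (\ref{onepoint}) is at most $C^d\sup_{\mathcal B}|\Pi|$. Since $d=o(E)$, we get $\sup_{\mathcal B}|\Pi|\geq e^{-(1+\kappa/3)E}$.

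\emph{Real perturbations.} The Remez inequality of Brudnyi and Ganzburg \cite{BG} states the following. If $\Pi$ is a real polynomial of degree at most $d$, $\mathcal B\subset\R^q$ is a convex body, and $S\subset\mathcal B$ has positive measure, then
$$
\sup_{\mathcal B}|\Pi|\leq\big(4q\operatorname{meas}\mathcal B/\operatorname{meas}S\big)^d\,\sup_S|\Pi|.
$$
It extends to complex-valued $\Pi$ by taking the real part of a suitable unimodular multiple. Let $S$ be the subset of $\mathcal B$ where $|\fS_k|<e^{-(1+\kappa)E}$. On $S$ we have $|\Pi|\leq e^{-\kappa E/2}\sup_{\mathcal B}|\Pi|$. Therefore
$$
\operatorname{meas}S\leq Ce^{-\kappa E/(2d)}\leq C\eps^{\kappa/32}.
$$

The vectors $k^j$ can be chosen measurably in $\eps$, and $\fS_k$ is measurable in $\eps$ by construction. Let $q_i(V)$ be the relative measure of the set of $\eps\in[2^{-i-1},2^{-i}]$ for which one of the $n$ inequalities fails. By Fubini's theorem, $\int_{\mathcal B}q_i\leq C2^{-i\kappa/32}$. These bounds are summable, so $q_i(V)\to0$ for almost every $V$. $\Box$

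\medskip
We can now prove the three claims. The function $\fS$ has at least $n+1$ critical points, by the Lusternik--Schnirelmann theorem, and we take the corresponding orbits. By (\ref{crude}), powers of $\eps$ are $e^{o(E_1)}$ and can be ignored.

\medskip\noindent{\em Claim (i).} If a vector is orthogonal to $k^1,\dots,k^{j-1}$, only harmonics with $\cE(k)\geq E_j$ contribute to its image under $D^2\fS$. By (\ref{upper}) and the min-max principle, the $j$th largest singular value of $D^2\fS$ is at most $Ce^{-(1-\delta)E_j}$. Now apply Proposition \ref{split}(ii).

\medskip\noindent{\em Claim (ii).} The largest difference of actions is $\max\fS-\min\fS$. It is at most $Ce^{-(1-\delta)E_1}$ by (\ref{upper}). It is at least $|\fS_{k^1}|$, which is bounded below in Proposition \ref{lower}.

\medskip\noindent{\em Claim (iii).} Fix a small $\kappa$ and take $\delta=\kappa/4$. By Propositions \ref{lattice} and \ref{lower}, for all $\eps$ outside a set of upper density $O(\kappa)$ we have, for each $j$,
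$$
|\fS_{k^j}|\geq e^{-(1+\kappa/4)E_j},\qquad
\cE(k)\geq(1+\kappa)E_j\ \text{ if }\ k\notin\operatorname{span}(k^1,\dots,k^{j-1}),\ k\neq\pm k^j.
$$
By (\ref{upper}), the latter harmonics satisfy $|\fS_k|\leq e^{-|k|}e^{-(1+\kappa/2)E_j}$.

Use the local coordinates $\beta_j=k^j\cdot\alpha$. This linear change and its inverse have norms at most $\eps^{-C}$. Only harmonics outside $\operatorname{span}(k^1,\dots,k^{j-1})$ depend on $\beta_j$. Hence
$$
\frac{\partial\fS}{\partial\beta_j}=-2|\fS_{k^j}|\big(\sin(\beta_j+\arg\fS_{k^j})+o(1)\big),
$$
with the error measured in the $C^1$ norm. It follows that $\fS$ has exactly $2^n|\det(k^1,\dots,k^n)|$ critical points. At each of them, the Hessian in $\beta$ is $\operatorname{diag}(2|\fS_{k^j}|)$ times a matrix $\operatorname{diag}(\pm1)+o(1)$. Its singular values are therefore $(2+o(1))|\fS_{k^j}|$. Proposition \ref{split}(ii) gives $\vartheta_j=e^{-(1+O(\kappa))E_j}$.

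\medskip
Finally, let $\kappa$ and $\delta=\kappa/4$ run through a sequence tending to zero, and let $R$ run through the integers. This excludes only countably many null sets of $V$. For a given $V$, we pass from each value of $\kappa$ to the next at a sufficiently small $\eps$. This turns the errors into $o(1)$ and the sets of good $\eps$ into one set of density one. $\Box$

\medskip\noindent{\em The family (\ref{two}).} This is a two-dimensional subspace of $\cV$, so (\ref{upper}) holds on it. We only need (\ref{onepoint}) inside its complexification. By symmetry, suppose $k_1\geq k_2\geq0$, and put $r=k_1$. Consider the Taylor coefficient of $s_1^{r-1}s_2$ in $\fS_k$. By equivariance, only products of $r$ harmonics with sum $k$ contribute to it. All of them must lie in $\cA=\{(1,-1),(1,0),(1,1)\}$.

This set satisfies the hypotheses of Lemma \ref{positive} and contains the increments used in (\ref{lind}). By (\ref{var}), the coefficient has modulus $\mu|\hat G(k\cdot w)|\sum_{B\in\cA}c_B(k)$, with $G=\cos x_0$. Now (\ref{lind}) and Cauchy's estimate on the unit bidisc give (\ref{onepoint}). The rest of the proof is unchanged.

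\section{Proof of Theorem \ref{sst}}

The potentials (\ref{tube}) are large in the scale of (\ref{model}), but they are small in the scale of (\ref{orig}). So we first average in the original variables, and then run a KAM iteration. Let $\cD'$ be $\cD$ with all its radii increased by $1$.

\subsubsection*{Averaging}
Write (\ref{orig}) as $h(J,Y)+W(\varphi,x)$. Regard $W$ as a small parameter in the finite-dimensional space $\C U\oplus\cV_\C$. Fix an integer $M\geq2/\delta$, and carry out Lie averaging over $\varphi$ up to order $M$ in $W$, with generators of zero $\varphi$-mean. Since $W$ is a trigonometric polynomial, only finitely many divisors occur. They have the form $k\cdot(\omega+J)+l\cdot\nabla K(Y)$ with $k\neq0$, and so do not vanish in a fixed neighbourhood of $J=Y=0$.

We obtain a canonical map $\Phi_W={\rm id}+O(\|W\|)$ such that
$$
(h+W)\circ\Phi_W=h+\langle W\rangle_\varphi+\sum_{j=2}^MZ_j(x,J,Y;W)+O(\|W\|^{M+1}).
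$$
It is holomorphic for $W$ and $(J,Y)$ in fixed small balls, and for angles in the strips of $\cD'$. Each $Z_j$ is a homogeneous polynomial of degree $j$ in $W$. The construction commutes with real translations of $\varphi$. As $Z_j$ does not depend on $\varphi$, we have $Z_j(\cdot\,;W^\sigma)=Z_j(\cdot\,;W)$ for real $\sigma$, and hence for all complex $\sigma$.

Now take $W=\eps U+\eps\mu V$, so that $\langle W\rangle_\varphi=\eps U$.
\begin{itemize}
\item If $\|V\|\leq\eps^{-1/4}$, then $\|W\|=O(\eps^{3/4})$. The $Z_j$ and the remainder are $O(\eps^{3/2})$.
\item For the potentials (\ref{tube}), $\|W\|=O(\eps^\delta)$, so the remainder is $O(\eps^2)$. The $Z_j$ take the same values as for $\sigma=0$, so they too are $O(\eps^2)$.
\end{itemize}
In both cases, after rescaling, the Hamiltonian becomes $w\cdot I+H_0+P_1$ with $\sup_{\cD'}|P_1|<C\seps$. Let $\fB$ be the open set of $V$ for which $\Phi_W$ is defined and this inequality holds.

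If $V$ does not depend on $x$, all the generators depend only on $(\varphi,J)$. If $V=0$, they vanish. If $V$ is real and $\|V\|\leq R$, then $\Phi_W$ is real and, in the rescaled variables, $O(\seps)$-close to the identity.

\subsubsection*{The KAM iteration}
This is Graff's scheme \cite{Gr}. We give the step, to show that it works for complex data and uniformly in $w$.

Put $\hat z=(\sin x_0,\dots,\sin x_m,y)$. At each stage write the Hamiltonian as
$$
{\rm const}+w\cdot I+Q+P^\flat,\qquad P^\flat=a(\varphi)+b(\varphi)\cdot I+d(\varphi)\cdot\hat z,
$$
where $Q$ and $dQ$ vanish on $\cT_0$, and $Q$ is close to $H_0$. Take the generator
$$
\Gamma=\xi\cdot\varphi+a_1(\varphi)+b_1(\varphi)\cdot I+d_1(\varphi)\cdot\hat z,\qquad\xi\in\C^n.
$$
We require $P^\flat+\{w\cdot I+Q,\Gamma\}$ to be constant up to terms of second order on $\cT_0$. With $D=w\cdot\partial_\varphi$ and the second derivatives of $Q$ evaluated on $\cT_0$, this means
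\begin{equation}\label{hom}
\begin{aligned}
Da_1&=a-\langle a\rangle,\\
Dd_1-Q_{zz}\cJ d_1&=d-Q_{zI}(\xi+\nabla a_1),\\
Db_1&=b-Q_{II}(\xi+\nabla a_1)+Q_{Iz}\cJ d_1.
\end{aligned}
\end{equation}

The first equation is solved by Fourier series, since $|k\cdot w|\geq|k\cdot\omega|$. In the second, $Q_{zz}\cJ$ is close to a constant hyperbolic matrix $B$. The inverse of $D-B$ is convolution along the real flow $\varphi+wt$ with an exponentially decaying kernel. It is therefore bounded on each strip, independently of $w$. A Neumann series gives $d_1$ as an affine function of $\xi$. Since $Q_{II}$ is close to the identity and $Q_{Iz}$ is small, there is a unique $\xi$ for which the third right-hand side has zero mean. This determines $b_1$. We normalize $a_1$ and $b_1$ to have zero mean.

Shrink all radii by $\Delta$. The vector field of $\Gamma$ is then bounded by $C\Delta^{-q}|P^\flat|$, with $q$ depending only on $n$ and $\tau$. By (\ref{hom}), the same bound holds for $Da_1$, $Db_1$ and $Dd_1$. Hence it holds for $\{w\cdot I,\Gamma\}$, apart from the constant $-w\cdot\xi$.

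Apply the time-one map of $\Gamma$ and use Taylor's formula. After increasing $q$, the new $P^\flat$ is at most $C\Delta^{-q}|P^\flat|^2$ modulo constants, and $Q$ changes by at most $C\Delta^{-q}|P^\flat|$. None of these constants depends on $\eps$. With $\Delta=2^{-j-2}$ at step $j$, the iteration converges quadratically for small $\eps$. The limit is a canonical map $\Psi:\cD\to\cD'$, which is $O(\seps)$-close to the identity and gives (i).

Every step is holomorphic in the data, preserves reality, and commutes with real translations of $\varphi$. If $P_1$ depends only on $(\varphi,I)$, then $d_1=0$ at every step. Thus $\Theta_V$, the composition of the rescaled $\Phi_W$ with $\Psi$, satisfies (ii) and (iii). $\Box$

\section{Appendix}
\renewcommand{\theproposition}{A.\arabic{proposition}}

The appendix contains two facts used above. The first relates the splitting angles to the Hessian of $\fS$. The second describes the successive minima of (\ref{cost}).

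\begin{proposition}\label{angles}
Let $V$ be real, $\|V\|\leq R$, and let $\alpha$ be a critical point of $\fS$. Along the corresponding orbit, $m$ of the principal angles are bounded away from zero. Up to factors between $\eps^C$ and $\eps^{-C}$, the splitting angles equal the singular values of $D^2\fS(\alpha)$.
\end{proposition}
{\bf Proof.} By Theorem \ref{sst}(iii) we may work with $\tilde H$. Let $\cM$ be the variational operator along the orbit. It maps functions $v=(\psi,I,\zeta)$ on $\R$, with norm $|v|_*+|\dot v|_\nu$, to measurable functions with norm $|\cdot|_\nu$. It is $O(\seps)$-close to the operator in (\ref{lin}) with $\Omega=0$, $\lambda=0$, $\ell=0$.

Hence, on each half-line, $\cM$ has a uniformly bounded right inverse. The values at $t=0$ of its kernels on the two half-lines are the tangent planes $E^\pm$ to the whiskers. These are $O(\seps)$-close to the unperturbed planes, whose intersection has dimension $n+1$. This proves the first statement.

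For a linear operator $T$ put
$$
s_j(T)=\inf_{\dim W=j}\ \sup_{0\neq v\in W}|Tv|/|v|.
$$
Suppose a linear map $\iota$ satisfies
\begin{equation}\label{compare}
|T'\iota v|\leq C|Tv|,\qquad |v|\leq C(|\iota v|+|Tv|).
\end{equation}
Then $s_j(T')\leq C's_j(T)$ whenever $s_j(T)$ is small. We use this to compare $\cM$ with two matrices.

The first is $T:E^-\oplus E^+\to\R^{2(n+1+m)}$, $T(e^-,e^+)=e^--e^+$. Its $n+1$ smallest singular values are $\sqrt{1-\cos\vartheta}$ for $\vartheta=0,\vartheta_n,\dots,\vartheta_1$, and all are $O(\seps)$. Given $(e^-,e^+)$, join the corresponding half-line solutions, removing the jump by a cut-off on $[0,1]$. Given $v$, subtract from it on each half-line the right inverse applied to $\cM v$, and evaluate at $0$. Both maps satisfy (\ref{compare}). So $s_j(T)\asymp s_j(\cM)$ for $j\leq n+1$.

For the second matrix, put
$$
c(v)=\Big(\int\chi\psi,\ \int\chi\,\dot\gamma\cdot\zeta\Big),\qquad \mathcal C(\lambda,\ell)=(0,\,-\lambda\chi,\,\ell\chi\cJ\dot\gamma).
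$$
By the proof of Proposition \ref{linear}, the operator $(v,\lambda,\ell)\mapsto(\cM v-\mathcal C(\lambda,\ell),\,c(v))$ has a uniformly bounded inverse. For $c\in\R^{n+1}$ define $v_c$ and $Sc\in\R^{n+1}$ by $\cM v_c=\mathcal C(Sc)$ and $c(v_c)=c$. Then
$$
|v-v_{c(v)}|+|Sc(v)|\leq C|\cM v|.
$$
So the maps $c\mapsto v_c$ and $v\mapsto c(v)$ satisfy (\ref{compare}), and $s_j(S)\asymp s_j(\cM)$ for $j\leq n+1$.

It remains to compute $S$. Differentiate the orbits of (\ref{forced}) in $\alpha$, in a direction $\xi\in\R^n$. By (\ref{gauge}), (\ref{grad}) and (\ref{energy}),
$$
S(\xi,0)=\big(D^2\fS\,\xi,\ -b\cdot D^2\fS\,\xi\big).
$$
The velocity of the orbit lies in $\ker\cM$, so its image under $c$ lies in $\ker S$. This image has norm $O(\eps^{-1/2})$, and its last component is bounded away from zero. After linear changes in the source and target which, together with their inverses, have norm $O(\eps^{-1/2})$, the matrix $S$ becomes $D^2\fS\oplus0$. $\Box$

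\begin{proposition}\label{lattice}
Let $\omega$ be badly approximable. Then $E_j\asymp\eps^{-1/(2n)}(\log(1/\eps))^{1-1/n}$ for all $j$. Moreover, let $\kappa\in(0,1)$. In each small dyadic interval of $\eps$, outside a subset of relative measure $C\kappa$, we have for all $j$
$$
\cE(k)\geq(1+\kappa)E_j\qquad\text{if}\quad k\notin\operatorname{span}(k^1,\dots,k^{j-1}),\quad k\neq\pm k^j.
$$
Here $C$ does not depend on $\kappa$.
\end{proposition}
{\bf Proof.} Write $\cE(k)=a(|k|+s|k\cdot\omega|)$, with $a=N^{-1}\log(1/\eps\mu)$ and $s=\rho/(a\seps)$. Put $\Lambda=s^{1/n}$. The inequality $|k\cdot\omega|\geq c|k|^{1-n}$ gives $E_1\geq c'a\Lambda$. The unit ball of $\cE/a$ has volume $\asymp1/s$. By Minkowski's second theorem, $\prod_j(E_j/a)\asymp\Lambda^n$. Hence $E_j\asymp a\Lambda$ for all $j$, which is the first claim.

On a dyadic interval of $\eps$, the quantities $a,s,\Lambda$ vary by bounded factors, and $|ds/d\eps|\asymp s/\eps$. Call $k$ a candidate if $\cE(k)\leq2E_n$ for some $\eps$ in the interval. Candidates satisfy $|k|\leq C\Lambda$. Their number is bounded, because distinct lattice points are at $\cE$-distance at least $E_1\asymp E_n$.

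Let $k\neq\pm k'$ be two candidates. For a suitable sign,
$$
\big|\,|k\cdot\omega|-|k'\cdot\omega|\,\big|=|(k\pm k')\cdot\omega|\geq c''\Lambda^{1-n}=c''\Lambda/s.
$$
So $(\cE(k)-\cE(k'))/a$ is an affine function of $s$ with slope at least $c''\Lambda/s$ in modulus. Therefore $|\cE(k)-\cE(k')|<\kappa E_n$ only on a set of relative measure $O(\kappa)$. Remove these sets for all pairs of candidates.

Now let $k$ be as in the statement, so that $\cE(k)\geq E_j$. If $k$ is a candidate, then $\cE(k)\geq E_j+\kappa E_n$. If it is not, then $\cE(k)>2E_n$. In both cases $\cE(k)\geq(1+\kappa)E_j$. $\Box$

\end{document}
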